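\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{{\bf g}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathsf m}
\newcommand{\PP}{\mathsf P}
\newcommand{\XX}{\mathsf X}
\newcommand{\LL}{\mathsf L}
\newcommand{\KK}{\mathrm K}

\title[The $2d$ string partition function]{The exact value of Polyakov's partition function in $2d$ bosonic string theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guillarmou, Rhodes and Vargas proved that Polyakov's integral over the moduli space of Riemann surfaces converges for one free boson coupled to Liouville theory. We compute this integral in every genus $\g\geq2$, for a boson with values in the line or in a circle of any radius. The result is the free energy of matrix quantum mechanics predicted by Gross and Klebanov. The only undetermined constant is the unit of the cosmological constant. The proof shows that the level loops of the boson organize the surface into a trivalent graph, whose law is given by the Feynman rules of a cubic field theory.
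\end{abstract}

\maketitle

\section{Introduction}

Physics offers two descriptions of a bosonic string moving in one dimension. In the first, due to Polyakov \cite{Po}, each genus contributes an integral over the moduli space of Riemann surfaces. In the second, the surface is replaced by the quantum mechanics of a large matrix, which reduces to free fermions and can be solved \cite{Kl}. The two descriptions are believed to be equivalent. If so, the vacuum amplitude in each genus must be an explicit expression in Bernoulli numbers, found by Gross and Klebanov \cite{GK}. We prove that it is.

\medskip
\textbf{Polyakov's partition function.} Let $M$ be a closed surface of genus $\g\geq2$, and let $(g_\tau)$ be hyperbolic metrics representing its moduli space $\mc M_\g$. For one free boson, the partition function constructed in \cite{GRV} is
\begin{equation}\label{Z}
Z_\g=\int_{\mc M_\g}\det(P_{g_\tau}^*P_{g_\tau})^{1/2}\,
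\frac{{\rm Vol}_{g_\tau}(M)}{\det'\Delta_{g_\tau}}
\int_\R e^{4(\g-1)c}\,\E\big[e^{-\mu e^{2c}\mc G_{g_\tau}(M)}\big]\,dc\,d\tau .
\end{equation}
Here $P_g$ is the conformal Killing operator, $\mc G_g$ is the critical ($\gamma=2$) multiplicative chaos of the Gaussian free field (GFF) with mean zero, and $d\tau$ is the Weil--Petersson measure. Integrals over moduli spaces are taken in the orbifold sense. The main theorem of \cite{GRV} states that Polyakov's integral converges for matter of central charge ${\bf c}_{\rm M}\leq1$. Its hardest case is ${\bf c}_{\rm M}=1$, which is \eqref{Z}.

For a boson with values in a circle of radius $R$, the partition function per unit length of the circle is obtained by multiplying the integrand of \eqref{Z} by
\[
\Theta_R(\tau)=\sum_{\omega\in H^1(M,\Z)}e^{-\pi R^2\|\omega\|_\tau^2},
\]
where $\|\cdot\|_\tau$ is the Hodge norm. We call it $Z_\g(R)$, so that $Z_\g(\infty)=Z_\g$. Define
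\[
\sum_{\g\geq0}f_\g(R)\,x^{2\g}=\frac{x}{\sin x}\cdot\frac{x/R}{\sin(x/R)} .
\]

\begin{theorem}[Value of the partition function]\label{main}
There is a constant $\kappa>0$ such that for all $\g\geq2$, $\mu>0$ and $R\in(0,\infty]$,
\[
Z_\g(R)=\frac\pi2\,(2\g-3)!\,f_\g(R)\Big(\frac\kappa\mu\Big)^{2\g-2}.
\]
In particular, with $B_{2\g}$ the Bernoulli numbers,
\[
Z_\g=\frac{\pi\,(2^{2\g-1}-1)\,|B_{2\g}|}{2\g(2\g-1)(2\g-2)}\Big(\frac\kappa\mu\Big)^{2\g-2}.
\]
\end{theorem}

The constant $\kappa$ reflects the normalizations of $\mc G_g$, $P_g$ and $d\tau$, and we do not compute it. It cancels in ratios such as $Z_3/Z_2^2=22320/(343\pi)$. The proof does not use the convergence theorem of \cite{GRV}. It says nothing about the value of the integral for ${\bf c}_{\rm M}<1$.

In genus one, Bershadsky and Klebanov \cite{BK} matched the two descriptions by a direct computation. Further evidence comes from numerical integration in low genus \cite{BRY}, recently extended to genus two \cite{CWYZ}. Collier, Eberhardt and Rodriguez \cite{CER} obtain a recursion for the amplitudes by physical arguments. We know of no published rigorous evaluation of \eqref{Z} in any genus $\g\geq2$.

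\medskip
\textbf{Level loops and Feynman graphs.} The level sets of a Morse function on a surface are parametrized by a trivalent graph, its Reeb graph. We show that the essential level loops of the boson have the same structure, and we find the law of the graph together with the levels and quantum lengths of the loops (Theorem \ref{feynman}). This law is given by the Feynman rules of the collective field theory of Das and Jevicki \cite{DJ}.

On the sphere we start from three results: the description of level loops by Wang and Wu \cite{WW1,WW2}, the welding theorem of Ang, Holden and Sun \cite{AHS2}, and the critical mating of trees of Aru, Holden, Powell and Sun \cite{AHPS}. We also need a relation between two clocks of the uniform exploration of ${\rm CLE}_4$. It was conjectured in \cite{AHPS}; Kammerer \cite{Ka} proved a weaker statement and gave heuristic reasons to doubt it. We prove it in Proposition \ref{clock}.

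To pass to higher genus, we show that the ghost determinant is the Jacobian of cutting a surface along a loop. The idea that ghosts are the Jacobian of conformal welding appears, for the sphere, in work of Baverez and Jego \cite{BJ}. Welding was used to identify the law of a modulus in \cite{ARS}. Finally, we must exclude graphs with vertices of positive genus. We deduce this from the Poisson summation formula for $\Theta_R$.

Throughout, $C$ denotes positive constants which depend neither on the topology nor on $R$.

\section{Geometric background and determinants}

\subsection{The ghost measure}
Surfaces are compact and oriented. They may be disconnected or have a boundary, and metrics extend smoothly to the double. Consider $\bar\partial$ as a real-linear operator from vector fields tangent to the boundary to Beltrami differentials, with $L^2$ norms. Its kernel is the Lie algebra of the automorphism group, and $\ker\bar\partial^*$ is the tangent space to moduli space.

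The \emph{ghost measure} $\m$ is $\det'(\bar\partial^*\bar\partial)^{1/2}$ times the volume form of $\ker\bar\partial^*$, divided by the Haar measure on automorphisms defined by the norm of $\ker\bar\partial$. On closed surfaces of genus $\g\geq2$ it equals $C^{\g-1}\det(P_g^*P_g)^{1/2}d\tau$. Indeed $P_g$ is a constant multiple of $\bar\partial$, and both $\zeta(0)$ and the dimension are proportional to $\g-1$.

To avoid automorphisms we sometimes add enough labelled interior points $p_1,\dots,p_k$, and again write $\m$ for $\m\otimes\prod{\rm dv}_g(p_i)$. This is a smooth measure on a manifold of dimension $d=2k-3\chi(S)$. Let $\beta=(\beta_1,\dots,\beta_d)$ be Beltrami differentials which vanish near the $p_i$ and form a basis of its tangent space. Let $\alpha(v)\in\R^{2k}$ list the averages of a vector field $v$ against small radial bump functions around the $p_i$, in holomorphic charts which are isometric at $p_i$. Then
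\begin{equation}\label{q}
\m_S(\beta)^2=\det q_S,\qquad q_S(v,a)=\|\bar\partial v+\textstyle\sum a_j\beta_j\|^2+|\alpha(v)|^2 .
\end{equation}
To see this, note that $(v,a)\mapsto(\bar\partial v+\sum a_j\beta_j,\alpha(v))$ is a bijection which differs from $\bar\partial$ by finite rank. Eliminating the part of $v$ orthogonal to $\ker\bar\partial$ produces $\det'(\bar\partial^*\bar\partial)$ and the squared determinant of a finite dimensional map. This map gives the harmonic part of $\sum a_j\beta_j$ and the displacement of the points, so its determinant is the Jacobian in the definition of $\m_S(\beta)$.

\subsection{Comparing four determinants}
Let $Y$ be a pair of circles. Take surfaces $U,U'$ on one side of $Y$, with $\chi(U)=\chi(U')$, and surfaces $O,O_0$ on the other side. Put
\begin{equation}\label{four}
S=U\cup O,\qquad S'=U'\cup O,\qquad S_0=U\cup O_0,\qquad S_0'=U'\cup O_0 .
\end{equation}
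The four metrics have the same germ along $Y$, and the labelled points lie in $O$ and $O_0$. Choose $\beta$ supported in $O$ which is a basis for both $S$ and $S'$, and likewise $\beta_0$ in $O_0$. A generic choice works.

Let $\mc C$ be the space of $H^{1/2}$ vector fields along $Y$. Let $\mc U,\mc U'\subset\mc C$ be the traces of holomorphic fields on $U,U'$, tangent to the boundary other than $Y$. Let $\mc O$ be the traces of fields on $O$ with $\bar\partial v\in{\rm span}\,\beta$ and $\alpha(v)=0$, and define $\mc O_0$ similarly. The bijectivity noted after \eqref{q} says that each of $\mc U,\mc U'$ is a complement of each of $\mc O,\mc O_0$. Let $\Xi:\mc U\to\mc U$ be the projection to $\mc U'$ along $\mc O$, followed by the projection to $\mc U$ along $\mc O_0$. The next lemma is in the spirit of the gluing formula of Loya and Park \cite{LP}.

\begin{lemma}\label{cross}
The operator $\Xi-1$ is smoothing, and
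\[
|\det\Xi|=\frac{\m_S(\beta)\,\m_{S_0'}(\beta_0)}{\m_{S_0}(\beta_0)\,\m_{S'}(\beta)} .
\]
\end{lemma}

\begin{proof}
Minimize the part of $q$ carried by each piece, with a given trace on $Y$. This gives nonnegative forms $N_U,N_{U'},N_O,N_{O_0}$ on $\mc C$, with kernels $\mc U,\mc U',\mc O,\mc O_0$. They are pseudodifferential of order one. The sum for two glued pieces is elliptic and positive, and $N_O-N_{O_0}$ is smoothing.

The gluing formula of \cite{BFK} writes $\det q_S$ as $\det(N_U+N_O)$ times a factor depending on $U$, a factor depending on $O$, and a constant depending on the germ along $Y$. The finite rank terms of $q_S$ are carried by $O$ and are included by taking Schur complements. So the square of the right side is $\delta(U)/\delta(U')$, where
\[
\delta(U)=\det\big((N_U+N_{O_0})^{-1}(N_U+N_O)\big).
\]

The projection on $\mc U$ along $\mc O$ is $(N_U+N_O)^{-1}N_O$. It therefore differs from the projection along $\mc O_0$ by a smoothing operator. Hence $\Xi-1$ is smoothing. So is $T-1$, where $T$ is the identity on $\mc U$ and sends $\mc O_0$ to $\mc O$ along $\mc U$. As $T$ is unipotent, $\det T=1$.

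The forms $N_U+N_{O_0}$ and $T^*(N_U+N_O)T$ both split along $\mc U\oplus\mc O_0$, and they agree on $\mc O_0$. Thus $\delta(U)$ is the determinant of $N_O$ relative to $N_{O_0}$ on $\mc U$. The same holds for $U'$. If $u\in\mc U$ projects to $u'\in\mc U'$ along $\mc O$, then $N_O(u')=N_O(u)$ and $N_{O_0}(u')=N_{O_0}(\Xi u)$. It follows that $\delta(U')=\delta(U)(\det\Xi)^{-2}$.
\end{proof}

\subsection{A change of variables}
A \emph{pattern} is a compact planar set $K$, possibly with extra data in a Polish space on which conformal maps act continuously. Let $\nu$ be a measure on patterns such that, for every conformal map $G$,
\begin{equation}\label{cov}
\nu(G(dK))=\rho(G,K)\,\nu(dK)
\end{equation}
on the patterns in its domain. We assume that $\rho>0$ is continuous when $G$ varies and $K$ is moved by conformal maps. We need to let $G$ depend on $K$, as in Ramer's theorem for Gaussian measures \cite{Ra}.

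Let $V_1\Subset V_2$ be annuli, and let $B(V)$ denote the Bergman space. Let $\Omega$ be a set of finite measure of pairs $(K,x)$, with $K\subset V_1$ and $x\in\R^d$. Assume that it is open under changes of $x$ and conformal deformations of $K$. Consider an injective Borel map
\[
\Phi(K,x)=\big(F_{K,x}(K),\,\xi(K,x)\big)
\]
on $\Omega$, with $F_{K,x}\in B(V_2)$ univalent and $\xi\in\R^d$. Assume that $(G,x)\mapsto(F_{G(K),x},\xi(G(K),x))$ is $C^1$ from $B(V_1)\times\R^d$ to $B(V_2)\times\R^d$ near $G={\rm id}$. Let $J(K,x)$ be the absolute Fredholm determinant of the derivative at $({\rm id},x)$ of
\[
(G,x')\mapsto\big(F_{K,x}^{-1}\circ F_{G(K),x'}\circ G,\ \xi(G(K),x')\big).
\]
It is defined because the restriction $B(V_2)\to B(V_1)$ is trace class.

\begin{lemma}\label{jac}
If $J>0$, then $(\nu\otimes dx)(\Phi(E))\leq\int_E\rho(F_{K,x},K)\,J\,d\nu\,dx$ for all Borel $E\subset\Omega$.
\end{lemma}

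\begin{proof}
Let $f\geq0$ be bounded and continuous on $\Omega$, and zero outside. Let $\Pi_N\to1$ be finite rank orthogonal projections of $B(V_2)$. Let $\delta_\eps$ be an approximate identity on ${\rm ran}\,\Pi_N\times\R^d$. Insert $\iint\delta_\eps(b-\Pi_NF_{K,x},\xi(K,x)-y)\,db\,dy=1$ in the integral of $f$. Keep only those $b$ which are univalent on $V_1$, and apply \eqref{cov} for each fixed $b$. With $K=b^{-1}(\tilde K)$, this gives
\[
\int f\,d\nu\,dx\ \geq\ \int\nu(d\tilde K)\,dy\iint\frac{f(K,x)}{\rho(b,K)}\,\delta_\eps\big(b-\Pi_NF_{K,x},\,\xi(K,x)-y\big)\,db\,dx .
\]
Suppose $(\tilde K,y)=\Phi(K_*,x_*)$. Without $\Pi_N$, the argument of $\delta_\eps$ has a zero at $(b,x)=(F_{K_*,x_*},x_*)$, with Jacobian $J(K_*,x_*)$. By the implicit function theorem, for large $N$ it has a nearby zero. These zeros converge, and so do their Jacobians, since the derivatives converge in trace norm. Fatou's lemma as $\eps\to0$, and again as $N\to\infty$, yields
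\[
\int f\,d\nu\,dx\geq\int_{\Phi(\Omega)}\frac f{\rho J}\circ\Phi^{-1}\,d\nu\,dy .
\]
This inequality between finite measures extends to Borel $f$. Take $f=\rho J1_E$.
\end{proof}

\section{Gaussian Free Field and level loops}

\subsection{The Polyakov measure}
Unless stated otherwise $2\leq R<\infty$, and $\T=\R/2\pi R\Z$. Free fields have covariance $-\log|z-z'|+O(1)$.

The matter measure $\XX_S$ lives on $\T$-valued fields $X$. It is a factor $\mathsf d(S)$ times the sum, over homotopy classes of harmonic maps $H:S\to\T$, of $e^{-\|dH\|^2/4\pi}$ times the law of $H+{\rm GFF}$. On a closed component, $\mathsf d=(\det'\Delta/{\rm Vol})^{-1/2}$ and the constant mode has measure $dx/2\pi$ on $\T$. On a bordered component, $X$ has a prescribed constant value on each boundary circle, and $\mathsf d=(\det\Delta_{\rm Dir})^{-1/2}$.

The Liouville measure $\LL_S$ lives on real fields $\phi$. It is the law of the Neumann GFF with constant mode $dc/2\pi$, multiplied by
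\[
({\det}'\Delta_{\rm Neu}/{\rm Vol})^{-1/2}\exp\Big(-\frac1{2\pi}\int_S{\rm Scal}_g\,\phi\,{\rm dv}_g\Big).
\]
Both measures are products over components. We write $A$ and $\ell$ for the critical chaos measures of $\phi$ in the bulk and on curves, and call them area and length.

Under $g\to e^\omega g$ and $\phi\to\phi-\omega$, the measures $\m$, $\XX_S$ and $\LL_S$ have anomalies with central charges $-26$, $1$ and $25$ \cite{Al,GRV,GRW}. The \emph{Polyakov measure} $\PP_S=\m\otimes\XX_S\otimes\LL_S$ is therefore a measure on surfaces with two fields, modulo conformal equivalence. We write $\PP_S(\ell)$ for its density with respect to a boundary length. If $S$ has two distinguished boundary circles, $\PP_S(\ell_1,t_1;\ell_2,t_2)$ is its density with respect to $d\ell_1d\ell_2$ when $X=t_1-\pi/2$ on the first circle and $X=t_2+\pi/2$ on the second.

We use the gluing property of free fields \cite{GKRV,GRW,GKR}, which combines the Markov property with \cite{BFK}. In the situation \eqref{four}, it gives
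\begin{equation}\label{sew}
\LL_{U\cup O}=\mc T\,\LL_{U\cup O_0}.
\end{equation}
The kernel $\mc T$ multiplies by a positive function of the trace on $Y$ and replaces the field on $O_0$ by a sample on $O$. \emph{It does not depend on $U$.} The factors $1/2\pi$ above were chosen to make this exact. The same holds for $\XX$, restricted to fields without winding along $Y$.

\subsection{Level loops}
We recall the properties of level lines that we need; see \cite{SS,WW1,WW2,ASW,AS,QW}. They hold almost surely for fixed levels. A \emph{Dirichlet domain with value $b$} is a Jordan domain in which $X$ is a GFF with boundary value $b$.

\smallskip
(L1) For each $t$, the field has a family $\mc L_t$ of disjoint simple curves, its lines of level $t$. Each has a lower and an upper side. Their trace on an open set is a measurable, conformally covariant function of $X-t$ on that set.

\smallskip
(L2) On the sphere, $\bigcup_{j\in\Z}\mc L_{t+\pi j}$ is a nested ${\rm CLE}_4$, so it is locally finite. Pick a loop from the counting measure on $\mc L_t$. Its law is a multiple of the ${\rm SLE}_4$ loop measure \cite{KW,ACSW}. Given the loop, its lower and upper sides are independent Dirichlet domains with values $t-\pi/2$ and $t+\pi/2$.

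\smallskip
(L3) Consider a Dirichlet domain with value $b$. If $|t-b|\geq\pi/2$, every line of level $t$ is a loop lying in the closed interior of a loop of the ${\rm CLE}_4$ of $X-b$. If $|t-b|<\pi/2$, there are also arcs ending on the boundary. They cut the domain into lower and upper \emph{faces}, which are Dirichlet domains with values $t\mp\pi/2$.

\smallskip
(L4) In a Dirichlet domain with value $b$, pass repeatedly to lower faces, with steps tending to zero. The domains reached with value $b-s$ are the unexplored domains at time $s$ of a uniform exploration of ${\rm CLE}_4$, in the sense of Werner and Wu \cite{WeWu}. The ${\rm CLE}$ loop around a given point is discovered at an exponential time of mean $\pi$. A loop discovered at time $s$ bounds a Dirichlet domain with value $b-s+\pi$. See \cite[Section 1.2]{WW1} and \cite[Section 6]{AS}.

\smallskip
For the locality in (L1), recall that given one arc of a loop chosen as in (L2), the field is a GFF off that arc. So the conditional intensity of the arcs in a disc, given $X$, involves only the field near the disc. Since $X$ determines the arcs, this intensity determines them too.

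By (L1) and local absolute continuity, $\mc L_t$ is defined for $t\in\T$ on every surface.

\begin{lemma}\label{loops}
On a closed surface, the following hold almost surely for fixed levels.

{\rm(a)} The lines are closed loops, and finitely many have diameter larger than a given $\delta>0$.

{\rm(b)} Two loops do not cross and share no arc. They can touch only where the upper side of a loop of level $t$ meets the lower side of a loop of level $t'\in(t,t+\pi)$.

{\rm(c)} Cut the surface along a level loop $\eta$. The other loops and their lengths are conformally invariant functions of the fields on the cut surface.

{\rm(d)} If $X$ has nonzero winding, then $\mc L_t$ contains a nonseparating loop.
\end{lemma}

\begin{proof}
(a) By (L1) and (L2), finitely many arcs of one real level cross a given small annulus. Only finitely many of the levels $t+2\pi Rj$ contribute. Indeed, given a crossing loop of level $b$, a local average of $X$ is Gaussian with mean $b+O(1)$ and bounded variance. So, on the event that this average is bounded, the expected number of such loops is summable over $j$. A line which did not close up would cross some annulus infinitely often.

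(b) The statement is local near a loop $\eta\in\mc L_t$, so we may use (L2). By (L3), a line of level $t'$ can reach the upper side of $\eta$ only if $t'\in(t,t+\pi)$, and the lower side only if $t'\in(t-\pi,t)$. Now exchange the roles of the two loops. On a common arc the field would have two different pairs of boundary values.

(c) For loops disjoint from $\eta$, use (L1). A loop $\eta'\in\mc L_{t'}$ touching $\eta$ has a free side, which $\eta$ does not touch, and the levels determine which side this is. Delete from the cut surface all arcs of level $t'$ ending on the boundary, and call the components faces. By (a), a thin neighbourhood of the free side meets none of these arcs. So $\eta'$ is a whole boundary component of a face. It is recovered from any one of its arcs by following the boundary of that face. Its length can be computed on the free side, because the two sides give the same length \cite{HP}.

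(d) Call a loop small if its diameter is less than a small fixed $\delta$. For a local real lift of $X$ and $b\in t+2\pi R\Z$, let $e_b(z)=\pm1$ record whether the outermost small loop of level $b$ around $z$ has its upper or its lower side outwards. By (L2), $e_b$ is locally constant off the large loops, and $e_b(z)\to\mp1$ in probability as $b\to\pm\infty$.

If all large loops separate, their complement carries the first homology of the surface. It then contains a closed curve along which $X$ increases by some $w\neq0$. Following this curve gives $e_b(z)=e_{b+w}(z)$ for all $b$, which contradicts the two limits.
\end{proof}

Define the \emph{level measure} on loops by $\sigma=\int_\T dt\sum_{\eta\in\mc L_t}\delta_\eta$.

On the sphere, let $D$ be one side of a $\sigma$-typical loop. Explore $D$ as in (L4), downwards if it is the lower side and upwards otherwise. Inside each discovered loop, start again in the opposite direction. This is the nested uniform exploration. We call the boundaries of the unexplored domains \emph{frontiers}.

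\begin{lemma}\label{tree}
Up to a $\sigma$-null set, the level loops in $\overline D$ around a given point $z$ are exactly the frontiers around $z$, and $\sigma$ is the exploration time $s$.
\end{lemma}

\begin{proof}
Say the exploration starts downwards. Until it enters a discovered loop, its frontiers are level loops, by the proof of Lemma \ref{loops}(c).

Let $O$ be the interior of a loop discovered when the frontier has level $t^*$. Suppose $\eta'\in\mc L_{t'}$, with $t'>t^*$, contains an arc in $O$ ending on $\partial O$. Let $D'$ be the upper side of $\eta'$. The frontiers just outside $O$, at rational levels increasing to $t^*$, accumulate on all of $\partial O$. By (L3), those lying in $D'$ stay in a compact subset of $D'$. Since $\partial O$ meets $\partial D'$, they eventually lie outside $D'$. Hence $\partial O$ does not meet $D'$, and $D'\subset O$. Neither $D'$ nor an upper face of $O$ contains an arc of level $t'$ reaching its boundary, so $D'$ is an upper face. Thus the loops in $\overline O$ obey the same rule as in the upper side of a typical loop. By induction, almost all frontiers are level loops.

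For the converse, we count loops around $z$ on the whole sphere. Let $\lambda$ be the mean increment of $-\log$(conformal radius) between consecutive loops of nested ${\rm CLE}_4$. By (L2), the expected $\sigma$-mass per unit of this coordinate is $\pi/\lambda$. By (L4) and the law of large numbers, the frontiers alone already have asymptotic density $\pi/\lambda$. The masses of the missed loops between consecutive discovered loops form a stationary sequence, by the previous paragraph. The ergodic theorem and Fatou's lemma show that their mean is zero.
\end{proof}

\section{Liouville Quantum gravity on the sphere}

\subsection{Cutting the sphere}

\begin{proposition}\label{sphere}
The measure $\PP_{\mathbb D}(\ell)$ has mass $C\ell^{-3}$, and its normalized Liouville field is the critical quantum disc of \cite{AHPS}. Under $\PP_{\mathbb S^2}\otimes\sigma$, the two sides of the loop have law
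\begin{equation}\label{weld}
C\int\ell\,d\ell\,dt\;\PP_{\mathbb D\sqcup\mathbb D}(\ell,t;\ell,t).
\end{equation}
\end{proposition}

\begin{proof}
The mass is given by the constant mode, and the matter field is described by (L2). For $\gamma<2$, the Liouville fields on the disc and the sphere, modulo M\"obius maps, are the quantum disc ${\rm QD}$ and the quantum sphere \cite{AHS1}. Cutting the latter along an ${\rm SLE}_{\gamma^2}$ loop gives $C\int\ell\,{\rm QD}(\ell)^{\otimes2}d\ell$ \cite{AHS2}; see also \cite{BJ}. We put both statements in a form which passes to the limit $\gamma\uparrow2$. Let $Q=2/\gamma+\gamma/2$.

Embed the disc of unit length so that the conformal barycentre of its length measure is an independent point. Give this point a continuous, compactly supported radial density $\chi$ with respect to hyperbolic area, and rotate uniformly. The resulting law is proportional to $e^{-Q\bar\phi}\chi(\text{barycentre})$ times the law of a Neumann GFF shifted to have unit length. Here $\bar\phi$ is the boundary average. If lengths are divided by $2-\gamma$, both laws converge jointly with their length measures \cite{AHPS,APS}. The density is continuous, so the identity persists.

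On the sphere, choose a point on each side of the loop from hyperbolic area, and weight by $e^{Q\phi}$ at these points. By Girsanov's theorem, the welding identity is equivalent to the following statement. Take a GFF on the cylinder and an independent loop with the ${\rm SLE}_{\gamma^2}$ shape law, weighted by $e^{(2-Q^2/2)\vartheta}$. Here $\vartheta\geq0$ is minus the logarithm of the product of the two conformal radii. Uniformize the two sides by half-cylinders, with uniform rotations. Then, modulo constants, the two transformed fields are independent Neumann GFFs.

The weight is at most $1$ and tends to $1$, and the shape laws converge as $\gamma\uparrow2$ \cite{ACSW}. So this statement holds for $\gamma=2$. The two lengths agree \cite{HP}, and the common constant mode has Lebesgue measure. Removing the weights at the two points gives \eqref{weld}.
\end{proof}

\subsection{Lengths and levels}
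The next statement combines \cite[Theorem 5.5]{AHPS}, \cite{AdS} and \cite[Section 1.3]{Ka}.

\begin{theorem}[Aru--Holden--Powell--Sun, A\"id\'ekon--Da Silva, Kammerer]\label{ahps}
The nested uniform exploration of an independent critical quantum disc of length $|\ell|$ can be coupled with a Brownian excursion in the upper half-plane, of horizontal displacement $\ell$, as follows.

Each branch has a second clock $h$, obtained by counting small discovered loops, which is a continuous and strictly increasing function of $s$. The domains unexplored at time $h$ correspond, with their inclusions, to the excursions above height $h$. Their areas are proportional to the durations. The displacement $\ell_h$ along a branch is right-continuous, and changes sign exactly when the branch enters a discovered loop. For fixed $h$, the length of the frontier is $|\ell_h|$.

Along the branch which always follows the longer frontier, $\log|\ell_h|$ is a L\'evy process in the clock $v=\int dh/|\ell_h|$, with L\'evy density $\sim Cx^{-2}$ at $0$.
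\end{theorem}

We take $\ell>0$ when the exploration goes upwards. Under It\^o's measure the displacement has law $C\ell^{-2}d\ell$. So $\PP_{\mathbb D}(|\ell|)$ corresponds to $C|\ell|^{-1}{\bf n}_\ell$, where ${\bf n}_\ell$ is the density of It\^o's measure with respect to $d\ell$.

Under It\^o's measure, $k$ uniform times span a binary tree. Every shape has the same weight $CC'^k$, the edge lengths have Lebesgue measure, and each edge carries two independent first passage paths \cite{LG}. With the weight $e^{-\mu A}$, the displacement along an edge of length $h$ therefore has Fourier transform $e^{-c_1h\sqrt{c_2\mu+p^2}}$. Fix $\mu_0=1/c_2$ and rescale $h$. Then the displacement is the killed L\'evy process with
\begin{equation}\label{levy}
{\bf E}_\ell\big[e^{ip(\ell_h-\ell)}\big]=e^{-h\sqrt{1+p^2}} .
\end{equation}
Its jump density is $\KK_1(|x|)/(\pi|x|)$ and its Green function is $\KK_0(|x|)/\pi$, where $\KK_0,\KK_1$ are the Bessel functions. It does not hit points. The displacement is additive at branch points and vanishes at leaves.

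From now on, $\PP_S^m$ denotes $\PP_S$ weighted by $e^{-\mu_0A(S)}$, with $m$ labelled \emph{marks} sampled from $A$. In particular $|\PP^1_{\mathbb D}(\ell)|=C\KK_0(\ell)/\ell$.

\begin{proposition}\label{clock}
Along every branch, $ds=dh/|\ell_h|$, and $|\ell_h|$ is the length of the frontier for almost every $s$. Hence the level satisfies $dt=dh/\ell_h$.
\end{proposition}

\begin{proof}
We view the disc as one side of a level loop $\eta_0$ on the sphere. By Lemma \ref{tree} and \eqref{weld}, an unexplored domain at a fixed level is again, up to absolute continuity, a quantum disc with an independent exploration. Theorem \ref{ahps} applies to it. Its length process agrees with the continuation of $|\ell_h|$ for almost every $h$, and so at the initial time by right-continuity. This proves the statement about lengths.

Fix $s$. Consider the pairs $(\eta_0,\eta)\in\mc L_t\times\mc L_{t-s}$ such that $\eta$ is the frontier at time $s$ on the branch from $\eta_0$ which follows the longer frontier. This condition can be read from the orientations and lengths of the loops between $\eta_0$ and $\eta$. By Lemmas \ref{loops}(c) and \ref{tree}, these are functions of the fields on the upper side of $\eta$. Now apply \eqref{weld} to $\eta$. Given the lengths up to time $s$, the lower side of $\eta$ is a quantum disc with an independent Dirichlet field. By scale invariance, $\log|\ell|$ is thus a L\'evy process in the clock $s$.

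Count its jumps of size in $[\eps,2\eps]$ before time $s$. This is a Poisson variable with mean proportional to $s$. By Theorem \ref{ahps}, $\eps$ times this variable converges in probability to $Cv(s)$. So $v(s)=cs$ for a deterministic constant $c$. Restarting at rational levels extends this to all branches.

To find $c$, follow the branch towards the mark under $\PP^1_{\mathbb D}(\ell)$. The mark is independent of $X$, so by (L4) sign changes occur at rate $1/\pi$ in the clock $s$. On the other hand, $\ell_h$ is the $\KK_0$-transform of \eqref{levy}. In the clock $v$, its initial rate of sign change is
\[
\frac{\ell}{\KK_0(\ell)}\int_0^\infty\frac{\KK_1(\ell+y)}{\pi(\ell+y)}\,\KK_0(y)\,dy ,
\]
which tends to $1/\pi$ as $\ell\to0$. Hence $c=1$.
\end{proof}

\subsection{Feynman measures}
Run \eqref{levy} together with $t_h=t+\int_0^hdh'/\ell_{h'}\in\T$. For $t,t'\in\T$, define the \emph{edge measure} on paths by
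\[
\mathbb G_{t,t'}=\int_\R d\ell\;{\bf E}_\ell\sum_{h>0:\ t_h=t'}|\ell_h|\,\delta_{(\ell,t)|_{[0,h]}} .
\]
Integrating over $t'$ gives a path with Lebesgue lifetime. The outgoing lengths at the two ends are $\ell_0$ and $-\ell_h$. The \emph{leg measure} $\mathbb K_{\ell,t}$ is the bridge measure from $\ell$ to $0$, with Lebesgue lifetime and initial level $t$. Its mass is $\KK_0(|\ell|)/\pi$.

Let $\Gamma$ be a connected trivalent graph with first Betti number $\g$ and $m$ labelled legs. Put these measures on its edges and legs, and integrate over the initial length of each leg. At each vertex put
\[
dt\;\delta(\ell_1+\ell_2+\ell_3),
\]
where $t$ is the common level and the $\ell_i$ are the outgoing lengths. The sum over $\Gamma$, with weights $1/|{\rm Aut}\,\Gamma|$, is the \emph{Feynman measure} $\mathbb F_{\g,m}$.

The Markov property gives a \emph{cutting rule}. If a point of an edge or a leg is chosen from $dh/|\ell_h|$, its state has measure $d\ell\,dt/|\ell|$, and the two halves carry the product of their edge or leg measures. This rule and the symmetry of \eqref{levy} show that the orientation of the edges is irrelevant.

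The next lemma shows that the delta functions make sense. Let $G_t$ be the law of the two outgoing lengths when levels are real and increase by $t$. Put $p=\sinh u$ and $p'=\sinh u'$.

\begin{lemma}\label{prop}
We have $\int e^{-i\ell p-i\ell'p'}dG_t=k_t(u,u')/(\cosh u\cosh u')$, where
\[
k_t=\frac1{(t+i(u-u'))^2}\quad(t\neq0),\qquad
k_0=\frac{\cosh u\cosh u'}{(p-p')^2}-\frac1{(u-u')^2}.
\]
Each $G_t$ has a density which is continuous off the axes and is $O(\KK_0(c|\ell|)\KK_0(c|\ell'|))$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\chi(\ell)=\int e^{i\ell p}\hat\chi(p)\,dp$ be a test function supported away from $0$, and let $k\neq0$ be real. Let $F$ be the decaying solution of $F'-kF=\partial_u[\hat\chi(\sinh u)]$. The function $f(\ell)=\int e^{i\ell\sinh u}F(u)\,du$ is bounded, and smooth off $0$. Integration by parts gives
\[
\big(\sqrt{1-\partial_\ell^2}-ik/\ell\big)f=\chi\qquad(\ell\neq0).
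\]
The process avoids $0$ and is killed at rate one. So Dynkin's formula gives $f(\ell)={\bf E}_\ell\int e^{ikt_h}\chi(\ell_h)\,dh$, with $t_0=0$. In the variable $E$ dual to $u$, the function $F$ is obtained from $\hat\chi(\sinh u)$ by the multiplier
\[
\frac E{E+ik}=\int_\R e^{ikt}\,|E|\,e^{tE}1_{tE<0}\,dt .
\]
Inverting the transforms in $k$ and $E$ proves the formula for almost every $t$.

For a general $t$ and $\ell>0$, apply the Markov property when the level first reaches $\eps$, on the event of no earlier sign change, and let $\eps\downarrow0$. This shows that $G_t$ on $\{\ell>0\}$ is the left limit in $t$ of the formula. After testing against $\chi$, this limit is uniform in $\ell$. On $\{\ell<0\}$ we get the right limit. This settles $t\neq0$.

For $t=0$, subtract from the left limit the measure $|\ell|1_{\ell<0}\delta(\ell+\ell')$, which vanishes on $\{\ell>0\}$ and has transform $(-0+i(p-p'))^{-2}$. Do the symmetric thing for the right limit. Both differences have the kernel
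\[
k_0=\tfrac14\sinh^{-2}\tfrac{u-u'}2-(u-u')^{-2}+\tfrac14\cosh^{-2}\tfrac{u+u'}2 .
\]
Finally, each $k_t$ is analytic and bounded in a strip. Shifting the contours in the inverse transform gives the last assertion.
\end{proof}

\section{Liouville Quantum gravity in higher genus}

\subsection{The law of the Reeb graph}
On a closed surface with $m$ marks, call a loop essential unless it bounds a disc without marks. By Lemma \ref{loops}(b), the isotopy classes of essential loops with positive $\sigma$-mass do not cross, and the loops of one class are linearly ordered.

Suppose these classes form a pants decomposition of the punctured surface, including the curves around the marks. Then we say that the \emph{Reeb graph} exists. It is the dual graph, and each edge carries the path of signed lengths and levels, parametrized by $\sigma$. The sign is positive when the upper side faces the direction of travel.

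\begin{theorem}\label{feynman}
There are constants $a,b,c>0$ with the following property. For $2\leq R<\infty$, $m\geq1$ and $2\g-2+m>0$, the Reeb graph of a closed surface of genus $\g$ exists $\PP^m$-almost everywhere, and its law is $a\,b^\g c^m\,\mathbb F_{\g,m}$.
\end{theorem}

The proof rests on two propositions, which we prove at the end of the section.

A \emph{slab} is a pair of loops $\eta_1\in\mc L_{t_1}$ and $\eta_2\in\mc L_{t_2}$, with $0<t_2-t_1<\pi$, which bound a closed annulus $K$, possibly pinched. We require that $\eta_1$, $\eta_2$ and almost all loops winding around $K$ have their upper sides in the direction from $\eta_1$ to $\eta_2$. By Lemma \ref{loops}(b), the outer sides of $\eta_1$ and $\eta_2$ do not touch, so $K$ has an annular neighbourhood. A slab carries a path $\mathfrak s$ from $(\ell_1,t_1)$ to $(\ell_2,t_2)$. Let $\mathbb G^\uparrow$ be the restriction of $\mathbb G$ to paths with $\ell>0$ along which the level increases by less than $\pi$.

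\begin{proposition}\label{cut}
Let $S$ be connected. Fix a topological type of oriented simple closed curve in its interior, and let $S'$ be the cut surface.

{\rm(a)} If the curve separates, cut along a loop of this type chosen under $\PP^0_S\otimes\sigma$. The result has law
\[
C\int\ell\,d\ell\,dt\;\PP^0_{S'}(\ell,t;\ell,t).
\]

{\rm(b)} Remove a slab of this type chosen under $\PP^0_S\otimes\sigma\otimes\sigma$. Its path and the remaining surface have law
\[
C\int dt_1\,dt_2\;\mathbb G^\uparrow_{t_1,t_2}(d\mathfrak s)\,\PP^0_{S'}(\ell_1,t_1;\ell_2,t_2).
\]
\end{proposition}

\begin{proposition}\label{sum}
For $\g\geq1$, the total mass of $\mathbb F_{\g,2}$ is $R\,(2\g-1)!\,f_\g(R)$.
\end{proposition}

\subsection{Proof of Theorems \ref{feynman} and \ref{main}}
We prove Theorem \ref{feynman} by induction on $\g$, for all $m$ at once.

\smallskip
\emph{Genus zero.} Choose from $\sigma$ a loop separating the first mark from the others. By \eqref{weld}, its two sides are described by $C\,{\bf n}_\ell\otimes{\bf n}_{-\ell}\,d\ell\,dt/|\ell|$. By Lemma \ref{tree} and Proposition \ref{clock}, the essential loops on each side form the tree spanned by the marks, whose law was described before \eqref{levy}. By the cutting rule, this is $ac^m\mathbb F_{0,m}$ with a point chosen on the first leg. The measure with a chosen point determines the measure without it.

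\smallskip
\emph{Adding a handle.} Let $\g\geq1$. Let $S'$ have genus $\g-1$, $m$ marks and two boundary circles, and let $0<t_2-t_1<\pi$. Since $R\geq2$, no level loop touches both circles. So the rule of Lemma \ref{loops}(c) defines the essential loops of $S'$ and their lengths, however $S'$ is completed. Let $\mathsf W$ be their law under $\PP^m_{S'}(\ell_1,t_1;\ell_2,t_2)$.

To find $\mathsf W$, take a closed surface of genus $\g-1$ with $m+2$ marks. Choose from $\sigma$ a loop $\eta_1$ on leg $m+1$ with the mark on its upper side, and a loop $\eta_2$ on leg $m+2$ with the mark on its lower side. When $0<t_2-t_1<\pi$, they are disjoint by Lemma \ref{loops}(b). Let $\mathbb F^\circ$ be $\mathbb F_{\g-1,m+2}$ with these two legs replaced by edges ending at the chosen states. We compute the law of the rest of the graph in two ways: by applying Proposition \ref{cut}(a) twice, and by the induction hypothesis and the cutting rule. This gives
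\[
C\,\mathsf W\prod_{i=1,2}\KK_0(\ell_i)\,d\ell_i\,dt_i
=a\,b^{\g-1}c^{m+2}\,\mathbb F^\circ\prod_{i=1,2}\frac{\KK_0(\ell_i)}{\pi\ell_i}\,d\ell_i\,dt_i .
\]

Now take a closed surface of genus $\g$ with $m$ marks, and a nonseparating slab containing no mark. Its essential loops are those of the slab and those of $S'$. So the Reeb graph exists. By Proposition \ref{cut}(b), the graph together with the slab has law
\[
C\,a\,b^{\g-1}c^{m+2}\int dt_1\,dt_2\,\frac{\mathbb G^\uparrow_{t_1,t_2}\,\mathbb F^\circ}{\ell_1\ell_2}.
\]
By the cutting rule, the integral is $\mathbb F_{\g,m}$ with an increasing segment chosen on a nonseparating edge. The symmetry factors agree, because removing the segment is a bijection which preserves automorphisms. We define $b=Cc^2$.

Let $N$ be the event that nonseparating loops have positive $\sigma$-mass. On $N$, the slabs just considered have positive measure, since frontiers at small times lie in any given neighbourhood of the starting loop. Hence the Reeb graph exists on $N$, and its law on $N$ is $ab^\g c^m\mathbb F_{\g,m}$.

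\smallskip
\emph{The event $N$ has full measure.} This event does not involve the marks, so take $m=2$. Let $\mathsf Z$ be the law of the modulus under $R^{-1}\PP^2$, restricted to zero winding. It does not depend on $R$, and
\[
M_\g(R):=R^{-1}|\PP^2|=\int\Theta_R\,d\mathsf Z .
\]
By Lemma \ref{loops}(d), the complement of $N$ has zero winding. With zero winding, $X$ lifts to a real field and $\sigma$ does not depend on $R$. By Proposition \ref{sum}, there are therefore $d\in[0,\infty]$ and $d'<\infty$, independent of $R\geq2$, such that
\[
|\mathsf Z|=d+d',\qquad \int(\Theta_R-1)\,d\mathsf Z=ab^\g c^2(2\g-1)!\,f_\g(R)-d' .
\]
Here $d$ is the mass of the complement of $N$.

The left side of the second identity is the Laplace transform, in $R^2$, of a positive measure on $(0,\infty)$. The right side is a polynomial in $R^{-2}$. By uniqueness of Laplace transforms, the identity holds for all $R>0$.

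The lattice $H^1(M,\Z)$ is isometric to its dual, so Poisson summation gives $\Theta_R=R^{-2\g}\Theta_{1/R}$. In particular $\Theta_{1/2}\geq4$, and so $|\mathsf Z|<\infty$. Thus $d<\infty$ and
\begin{equation}\label{M}
M_\g(R)=d+ab^\g c^2(2\g-1)!\,f_\g(R)\qquad(R>0).
\end{equation}
Both $M_\g$ and $f_\g$ satisfy $\varphi(R)=R^{-2\g}\varphi(1/R)$. Hence $d=R^{-2\g}d$, and $d=0$. This proves Theorem \ref{feynman}.

\smallskip
\emph{Conclusion.} By dominated convergence, \eqref{M} extends to $R=\infty$. We fix one constant on the flat torus $\mathbb C/(\Z+\tau\Z)$, with $\tau_2={\rm Im}\,\tau$. There $\det'(\bar\partial^*\bar\partial)^{1/2}=4\det'\Delta$, the volume form on moduli is $d^2\tau/4\tau_2$, and the automorphism group has volume $2\tau_2^2$. The two fields contribute $\tau_2/\det'\Delta$, and the Liouville constant mode contributes $1/(4\pi\mu_0^2)$. Therefore
\[
M_1(\infty)=\frac1{4\pi\mu_0^2}\int\frac{d^2\tau}{2\tau_2^2}=\frac1{24\mu_0^2}.
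\]
Since $f_1(\infty)=1/6$, we get $abc^2=1/(4\mu_0^2)$.

For $\g\geq2$, the constant mode shows that $Z_\g(R)$ is proportional to $\mu^{2-2\g}$. Two marks amount to two derivatives in $\mu$. Comparing normalizations, at $\mu=\mu_0$ we have
\[
(2\g-2)(2\g-1)\,\mu_0^{-2}\,Z_\g(R)=2\pi\,C^{\g-1}M_\g(R).
\]
Together with \eqref{M}, this is Theorem \ref{main}, with $\kappa^2=Cb\mu_0^2$. \qed

\subsection{Proof of Proposition \ref{cut}}
\emph{Step 1: the sphere.} Here (a) is \eqref{weld}. For (b), Lemma \ref{loops}(c) shows that the slab and the disc beyond $\eta_2$ are functions of the fields on the upper side of $\eta_1$. The symmetric statement holds too. By \eqref{weld}, given the path and the area of the slab, the two discs are thus independent, with the normalized laws $\PP_{\mathbb D}(\ell_i)$. If we put one mark in each disc, the path has law $C\,\mathbb G^\uparrow_{t_1,t_2}\prod_i\KK_0(\ell_i)\ell_i^{-1}dt_i$, as in genus zero above. Dividing by the masses $|\PP^1_{\mathbb D}(\ell_i)|$ gives (b).

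We now transfer both identities to $S$. Fix $t_1$. The pattern $K$ is the loop, or the slab together with $t_2$ and the loops winding around it. Let $\nu$ be its intensity on the sphere. It is finite on the patterns winding around a fixed annulus.

\smallskip
\emph{Step 2: the matter field.} Let $U$ be an annulus around $K$, with a metric $g$. Give $U'=U\setminus K$ a conformal metric which is smooth up to its ideal boundary and equals $g$ near $Y=\partial U$. Use the notation \eqref{four}, where $O_0$ is two discs and $S_0$ is the sphere. By (L2), the pair $(K,X|_{S_0'})$ has law
\[
\hat\nu(dK)\,\XX_{S_0'},\qquad \hat\nu=\frac{\mathsf d(S_0)}{\mathsf d(S_0')}\,\nu .
\]
Patterns in $U$ are functions of $X|_U$. So \eqref{sew}, applied to $U$ and to $U'$, shows that on $S$ the pair $(K,X|_{S'})$ has law $\hat\nu(dK)\,\XX_{S'}$.

Taking $S$ to be another sphere, we see that $\hat\nu$ does not depend on the embedding of $U$ in the sphere. Thus \eqref{cov} holds, and $\rho$ is a ratio of four determinants, which is continuous under deformations. Since the dependence on the metrics is given by the conformal anomaly, we may let the metrics depend on $K$.

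\smallskip
\emph{Step 3: the moduli.} Add enough auxiliary points, sampled from hyperbolic area, to each component of $S'$ and $S_0'$. This does not change the content of the identities, and it removes all automorphisms. We may also replace hyperbolic area by ${\rm dv}_g$, for a metric depending only on the pointed cut surface.

Work on small open sets of the two moduli spaces, with coordinates $\tau'$ and $\tau_0'$. Choose smooth families of metrics which all contain the same pair $U''$ of flat collars along the two new boundary circles. Let $U'\subset U''$ be half of these collars. A pair $(S,K)$ is then equivalent to a pair $(\tau',U)$, where $U=K\cup U'$ is an annulus with parametrized boundary. Choose the metric on $U$ as a measurable function of $U$.

Let $\Lambda(d\tau',dU)$ be the image of $\m(d\tau)\hat\nu(dK)$, and let $\Lambda_0$ be its analogue on the sphere. We claim that
\begin{equation}\label{swap}
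\Lambda(d\tau',dU)\,\m(d\tau_0')=\Lambda_0(d\tau_0',dU)\,\m(d\tau').
\end{equation}
Let $\Phi:(K,\tau,\tau_0')\mapsto(\tilde K,\tau_0,\tau')$ be the bijection which removes the pattern from $S$ and inserts it in $S_0'$. The claim says that $\Phi$ preserves $\m\otimes\hat\nu\otimes\m$.

Locally in moduli space, the surfaces are obtained by deforming the complex structure in a small disc, so they share any annulus avoiding that disc. We can therefore cover the domain of $\Phi$ by countably many sets on which $U\subset V_1\Subset V_2\Subset K\cup U''$, for fixed planar annuli $V_1,V_2$. Then $\tilde K=F(K)$, where $F$ is the identity of $K\cup U''$ read in the charts of $S$ and $S_0$. Replacing $K$ by $G(K)$ amounts to regluing the same piece to $O$ by $G$. By the Ahlfors--Bers theorem, $(F,\tau_0,\tau')$ depends smoothly on $(G,\tau,\tau_0')$. So we are in the setting of Lemma \ref{jac}.

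We compute $J$. A family of surfaces with a distinguished copy of $U$ identifies the first order deformations of $O$ with the sum of $\mc U$ and the tangent space to moduli. The same holds for $U'$ and for $O_0$. Changing the family changes this identification by a unipotent map, which differs from the identity by finite rank and does not affect $J$. So we may assume that the four families are generated by $\beta$ and $\beta_0$.

A variation of $\tau$ or $\tau_0'$ then produces the same variation of $\tau'$ or $\tau_0$, and leaves $F$ fixed. Consider next a variation $u\in\mc U$ of the embedding of $U$ in $S$. Modulo $\mc O$, that is, up to a variation of $\tau'$, it equals a variation $u'\in\mc U'$ of the embedding of $U'$ in $S'$. The same $u'$ is used in gluing to $O_0$, and $u'=\Xi u$ modulo $\mc O_0$. The derivative is thus block triangular, and $J=|\det\Xi|$.

By Lemma \ref{cross}, $J$ cancels the ratio of the ghost densities. By Step 2, $\rho$ cancels the ratio of the densities $d\hat\nu/d\nu$. So Lemma \ref{jac} gives one inequality in \eqref{swap}. Applying it to $\Phi^{-1}$ gives the other.

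\smallskip
\emph{Step 4: the Liouville field.} By \eqref{swap}, $\Lambda=\m\otimes w$ and $\Lambda_0=\m\otimes w$ with the same measure $w(dU)$. By Step 2, before weighting by area, the law on $S$ is obtained by cutting from
\[
\m(d\tau')\int w(dU)\;\XX_{S'}\otimes\LL_{U\cup O},
\]
and similarly on the sphere. On the sphere, Step 1 identifies the result for almost every $\tau_0'$. Fix such a $\tau_0'$, drop the matter factor, and apply $\mc T$ to this identity.

The kernel $\mc T$ depends only on $(\tau',\tau_0')$. It commutes with cutting, and leaves the path, the area of $K$ and the boundary lengths unchanged. By \eqref{sew}, it turns $\LL_{U\cup O_0}$ into $\LL_{U\cup O}$, and $\LL_{S_0'}$ into $\LL_{S'}$. Multiplying by $e^{-\mu_0A(S')}\m(d\tau')\XX_{S'}$, we obtain the identity on $S$, with the same constant. \qed

\subsection{Proof of Proposition \ref{sum}}
The graphs have $n=2\g$ vertices. Put $L=2\pi R$ and $\mathsf s(z)=2R\sin(z/2R)$.

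\smallskip
\emph{Step 1: Fourier transform.} Fix distinct levels for the vertices, and write each delta function as a Fourier integral. This is justified by replacing it with a narrow Gaussian and using the bounds of Lemma \ref{prop}. Attach the variable $z=t-iu$ to each vertex, and sum $k_t$ over $t+L\Z$.

A vertex then has weight $dt\,du/(2\pi\cosh^2u)$, and a leg has weight $1$. An edge between distinct vertices has weight $\mathsf s(z-z')^{-2}$. An edge from a vertex to itself has weight
\[
\theta(u)=\sum_{j\neq0}\frac1{(jL)^2}+k_0(u,u)=\frac1{12R^2}+\frac16-\frac14\tanh^2u .
\]
Let $j(z)$ be a formal Gaussian field with covariance $\mathsf s(z-z')^{-2}$. By Wick's formula, the sum over connected graphs is a cumulant:
\[
|\mathbb F_{\g,2}|=\frac1{n!}\int_{\T^n}\partial_\delta^2\big|_{\delta=0}\big\langle V(t_1);\dots;V(t_n)\big\rangle\,dt,
\]
\[
V(t)=\int_\R\frac{du}{2\pi\cosh^2u}\Big[\frac16:\!(j+\delta)^3\!:+\frac{\theta(u)}2(j+\delta)\Big](t-iu).
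\]

\smallskip
\emph{Step 2: fermions.} Let $B(z,w)=\ :\!\exp\int_w^z(j+\delta)\!:/\mathsf s(z-w)$. The coefficients of $x^0$ and $x^2$ in $B(z+x/2,z-x/2)$ are
\[
B^{(0)}=j+\delta,\qquad B^{(2)}=\frac16:\!(j+\delta)^3\!:+\frac{j''}{24}+\frac{j+\delta}{24R^2}.
\]
We have $\partial_z^2=-\partial_u^2$ and $(\cosh^{-2}u)''=(6\tanh^2u-2)\cosh^{-2}u$. Integration by parts therefore gives
\[
V(t)=\int\frac{du}{2\pi\cosh^2u}\Big[B^{(2)}+\frac18\tanh^2u\;B^{(0)}\Big].
\]
By Cauchy's determinant formula,
\[
\Big\langle\prod_iB(z_i,w_i)\Big\rangle=e^{\delta\sum(z_i-w_i)}\det\frac1{\mathsf s(z_i-w_k)} .
\]
So the cumulant is $(-1)^{n-1}$ times a sum over $n$-cycles. For $0<{\rm Re}\,z<L$,
\[
\frac1{\mathsf s(z)}=\int_\R\frac{e^{-zE}}{1+e^{-LE}}\,dE ,
\]
and $1/\mathsf s$ is antiperiodic. Insert this formula along a cycle. The vertex between energies $E$ and $E'$ contributes $W(E-\delta,E'-\delta)$, where
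\[
W(E,E')=\int\frac{e^{i(E'-E)u}\,du}{4\pi\cosh^2u}\Big[\Big(\frac{E+E'}2\Big)^2+\frac14\tanh^2u\Big].
\]
With $y=\cosh u$, this is the Fourier kernel of the operator
\[
W=-\tfrac12\,y^{-1/2}\partial_u\,y^{-1}\partial_u\,y^{-1/2}.
\]

The integral over levels equals $\sum_\omega\prod_i(i\omega+E_i)^{-1}$, where $\omega\in(2\Z+1)\pi/L$. This is $(-1)^{n-1}$ times the divided difference $\varphi[E_1,\dots,E_n]$ of $\varphi(E)=\frac L2\tanh\frac{LE}2$. All integrals converge absolutely. Indeed $W$ decays exponentially in $E-E'$ and grows polynomially, and the integrand in the levels is at most $e^{-L\min|E_i|}$ when the $E_i$ have the same sign.

Shift all the $E_i$ by $\delta$ and differentiate twice. With the probability density $\varrho(E)=\frac L4\cosh^{-2}\frac{LE}2$, we obtain
\begin{equation}\label{trace}
\begin{split}
|\mathbb F_{\g,2}|&=\frac Ln\int\prod_{i\in\Z/n}W(E_i,E_{i+1})\;\varrho'[E_1,\dots,E_n]\,dE\\
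&=L\;{\rm Tr}\,[\eps^n]\,\varrho(H_0+\eps W),\qquad H_0=-i\partial_u .
\end{split}
\end{equation}
Here $\varrho(H_0+\eps W)$ is the formal series obtained by inserting the Dyson series of $e^{ix(H_0+\eps W)}$ in the Fourier integral of $\varrho$. Its $n$th coefficient has a Schwartz kernel, which is the product of $n$ factors $W$ with $\varrho[E_0,\dots,E_n]$, integrated over the intermediate energies. Cyclic symmetrization on the diagonal gives the second equality.

\smallskip
\emph{Step 3: the trace.} Solve $[H_0,\Omega_k]=-W\Omega_{k-1}$ with $\Omega_0=1$, by differential operators whose coefficients vanish at $u=-\infty$. The formal series $\Omega=\sum\eps^k\Omega_k$ satisfies $(H_0+\eps W)\Omega=\Omega H_0$. It is unitary, because $\Omega^*\Omega$ commutes with $H_0$ and equals $1$ at $-\infty$. Hence $\varrho(H_0+\eps W)=\Omega\varrho(H_0)\Omega^*$. With $\psi_E=\Omega e^{iEu}$, formula \eqref{trace} becomes
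\[
|\mathbb F_{\g,2}|=R\int\varrho(E)\int[\eps^n]\,|\psi_E(u)|^2\,du\,dE .
\]

In the variable $p=\sinh u$, the function $\tilde\psi=y^{-1/2}\psi_E$ satisfies
\[
(y-i\eps\partial_p)^2\tilde\psi=(p^2+1+2\eps E)\,\tilde\psi .
\]
So $r=|\tilde\psi|^2$ solves
\[
\tfrac14\eps^2r'''+(p^2+1+2\eps E)\,r'+p\,r=0,\qquad yr\to1\ \text{ as }p\to-\infty .
\]
These conditions determine the formal series $r$ order by order. The solution is
\[
r=\int_0^\infty\Big(\frac{2\eps}{\pi\sin2\eps x}\Big)^{1/2}\exp\Big(-(1+2\eps E)x-p^2\,\frac{\tan\eps x}\eps\Big)dx ,
\]
where the integrand is expanded in $\eps$ before integration. This is checked by one integration by parts in $x$.

We have $|\psi_E|^2du=r\,dp$. The Gaussian integral over $p$ turns the integrand into $e^{-(1+2\eps E)x}\eps/\sin\eps x$. Moreover $\int\varrho(E)e^{-2\eps xE}dE=(\eps x/R)/\sin(\eps x/R)$. Therefore
\[
|\mathbb F_{\g,2}|=R\int_0^\infty e^{-x}\,[\eps^{2\g}]\Big(\frac{\eps x}{\sin\eps x}\cdot\frac{\eps x/R}{\sin(\eps x/R)}\Big)\frac{dx}x=R\,(2\g-1)!\,f_\g(R).\qed
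\]

\subsection{Relation with matrix quantum mechanics}
Up to a gauge transformation and a constant factor, $H_0+\eps W$ is the inverted harmonic oscillator $-\eps^2\partial_p^2-p^2-1$. This is the one-particle Hamiltonian of the matrix model \cite{GK,Kl}. In our derivation, the eigenvalue $p$ is the Fourier variable of the length of a level loop, and Euclidean time is its level.

The symmetry $R\leftrightarrow1/R$ is not visible on individual graphs. That their sum has this symmetry at the radius required by Poisson summation is an independent check of Proposition \ref{clock}, including the value of its constant.

\end{document}
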